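\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\C{\mathbb C}
\def\G{\Gamma}\def\OO{\mathcal O}\def\fc{\mathfrak c}
\def\Ql{\overline{\mathbb Q}_\ell}
\def\Frob{{\rm Frob}}\def\Tr{{\rm Tr}}\def\ord{{\rm ord}}
\def\Fil{{\rm Fil}}\def\As{{\rm As}}\def\Ad{{\rm Ad}}\def\Ind{{\rm Ind}}

\begin{document}

\title[ASD congruences and automorphy in dimension two]
{Atkin and Swinnerton-Dyer congruence relations and automorphy in dimension two and odd weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Scholl representation attached to any two-dimensional space of
cusp forms of odd weight $k\ge3$, defined over a totally real field, is potentially
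automorphic, and that its $L$-function has meromorphic continuation. Over $\Q$ there
are two cases. If the normalized determinant is trivial, the $L$-function is that of
$f\times h$ for congruence forms of weights $k$ and $1$, and the conjecture of Atkin
and Swinnerton-Dyer holds at almost all primes. Otherwise the representation is an
Asai representation of weight $(k,1)$ from a real quadratic field, and three-term
congruences hold at a set of primes of density at least one half. Neither symmetries
of the group nor ordinary primes are assumed. A cubic cover of $X^1(5)$ gives an
example of the second kind with monodromy group $O_4$.
\end{abstract}

\maketitle

\section{Introduction}

The coefficients of a Hecke eigenform of weight $k$ obey a three-term recursion at
each good prime $p$. Atkin and Swinnerton-Dyer \cite{ASD} found experimentally that a
$p$-adic form of this recursion survives on noncongruence subgroups. In their examples
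the space of cusp forms had a $p$-adic basis, each member of which satisfied
\begin{equation}\label{asd}
a(np)-A\,a(n)+B\,a(n/p)\equiv0 \pmod{p^{(k-1)(1+\ord_pn)}}\qquad(n\ge1)
\end{equation}
with algebraic integers $A$ and $B$. Scholl \cite{Sch85} attached to a $d$-dimensional
space a compatible system of $2d$-dimensional Galois representations and proved
congruences with $2d+1$ terms. Two questions have guided the subject since. When can
these congruences be shortened to \eqref{asd}? Are the representations automorphic?

For $d=1$ over $\Q$ both are settled, by \cite{Sch85} and by Serre's conjecture
\cite{KW}. For $d\ge2$ each meets an obstacle. Scholl's derivation of \eqref{asd}
needs $p$ to be ordinary, and ordinary primes are hard to produce; even for
Ramanujan's $\Delta$ their infinitude is very recent \cite{Ord}. At other primes
\eqref{asd} can fail, already for $d=2$ \cite{Kib,KS}. As for automorphy, each
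Hodge--Tate weight occurs $d$ times, so the usual lifting theorems do not apply.

Most progress has come from groups with extra symmetries. After the example of Li,
Long and Yang \cite{LLY}, Atkin, Li and Long \cite{ALL} treated a two-dimensional
space of weight $3$ on a cyclic cover of $X^1(5)$. Using an action of the quaternion
group, they proved \eqref{asd} at all odd primes and identified the $L$-function with
that of $f\times h$, where $f$ has weight $3$ and $h$ has weight $1$. Quaternion
multiplication is treated in general in \cite{ALLL}, and a tower of cyclic covers in
\cite{LLL}. Liu and Yu \cite{LY} used instead the orthogonal pairing present in odd
weight, and obtained automorphy or potential automorphy for several classes of
four-dimensional representations.

In the present paper we treat every two-dimensional space of odd weight $k\ge3$. The
space may be all of $S_k(\G)$, or a piece cut out by correspondences as in \cite{ALL}.
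Over $\Q$, the normalized determinant of its Scholl representation defines a field
$E$, which is $\Q$ or real quadratic. We prove the following.
\begin{itemize}
\item[1)] Over any totally real field, the Scholl representation is potentially
automorphic, and its $L$-function has meromorphic continuation and a functional
equation (Theorem \ref{main}).
\item[2)] If $E=\Q$, the $L$-function is that of $f\times h$ with $f$, $h$ of weights
$k$, $1$. For almost all $p$ there is a basis satisfying \eqref{asd}, with $A$ equal to
a root of unity times the $p$th coefficient of $f$ (Theorems \ref{fxh} and \ref{ASD}).
\item[3)] If $E\ne\Q$, the representation is a twisted Asai representation of weight
$(k,1)$. A basis satisfying \eqref{asd} exists at all primes split in $E$ outside a set
of density zero. In weight $3$ with monodromy group $O_4$, it exists at a set of primes
of density one (Proposition \ref{tensor} and Theorem \ref{ASD}).
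\end{itemize}
For the full space $S_3(\G)$ of a torsion-free group with regular cusps, $E$ is
generated by the square root of the product of the cusp widths. So the shape of the
$L$-function found in \cite{ALL} is forced by a determinant, with or without symmetries.

Statement 1) also applies to every surface over $\Q$ with $p_g=2$ and maximal Picard
number; the case $p_g=1$ is due to Livn\'e \cite{Liv}. It applies as well to a tower of
non-normal subgroups of $\G^1(5)$ whose Scholl representations have unbounded
dimension. The first group in this tower has $E=\Q(\sqrt3)$ and monodromy group $O_4$,
so its representation does not split into two-dimensional pieces over any number field.

The automorphy in 2) is close to results of \cite{LY}, and the tensor decomposition we
use appears there. The main new case is $E\neq\Q$. It needs a modularity lifting theorem
in partial weight one, which we prove as Theorem \ref{lifting}. The idea of combining
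the $\ell$-adic forms attached to the two Frobenius eigenvalues is due to Buzzard and
Taylor \cite{BT}, and was extended to parallel weight one in \cite{Kas,PS}. In place of
their analytic continuation we count poles along the supersingular locus. This count
was suggested by the weight one Hecke operators of \cite{CG,ERX} and the estimates
in \cite{BP}.

We do not treat even weight or irreducible pieces with $d\ge3$. When $E\ne\Q$ we obtain
automorphy only after a finite extension. Our bases are $p$-adic, as in \cite{ASD}, and
we do not show that they can be chosen over a number field.

The paper is arranged as follows. Sec.~2 introduces the groups, and Sec.~3 the
representations with their determinants and traces. In Sec.~4 we decompose the
representations as tensor products. The case $E=\Q$ is settled in Sec.~5, and the
congruences are proved in Sec.~6. Sec.~7 contains the lifting theorem, which is applied
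in Sec.~8.

\section{The groups}

\subsection{Conventions}
Throughout, $k=2m+1\ge3$, and $\G$ is a subgroup of finite index in $SL_2(\Z)$ not
containing $-I$. We say that $\G$ is defined over a number field $K$ if its modular
curve, the $j$-map, the cusp $\infty$ and the bundle of weight one forms have models over
$K$, as in \cite[\S2]{KS}. We write $G_K$ for the absolute Galois group. Frobenius
elements are geometric, and the cyclotomic character $\chi_\ell$ has Hodge--Tate weight
$-1$.

\subsection{The groups $\Delta_n$}
The universal elliptic curve over $X^1(5)$ is
\begin{equation}\label{family}
y^2+(1-t)xy-ty=x^3-tx^2,
\end{equation}
with discriminant $t^5(t^2-11t-1)$. The cusps $t=0,\infty$ have width $5$, and the cusps
$t=(11\pm5\sqrt5)/2$ have width $1$. For odd $n\ge3$, the equations
$$s=\sqrt5\,(z+z^{-1}),\qquad t=\tfrac{11}2+\tfrac{5\sqrt5}4(z^n+z^{-n})$$
express $t$ as a polynomial of degree $n$ in $s$ with rational coefficients. It is a
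rescaled Chebyshev polynomial, branched only over $\infty$ and the two cusps of width $1$.
It therefore defines a subgroup $\Delta_n$ of index $n$ in $\G^1(5)$, defined over $\Q$.
For $n=3$ it is
\begin{equation}\label{cubic}
t=(s^3-15s+22)/4,
\end{equation}
and the cusp widths of $\Delta_3$ are $15,5,5,5,2,2,1,1$. Put $K_e=\Q(\cos 2\pi/e)$.

\begin{prop}\label{tower}
The Scholl representation of $S_3(\Delta_n)$ has dimension $2(n-1)$. Over $\Ql$ it is a
sum, over the divisors $e>1$ of $n$, of representations induced from four-dimensional
representations of $G_{K_e}$. Each of the latter is cut out by a self-adjoint idempotent
correspondence, defined over $K_e$ and with coefficients in $K_e$.
\end{prop}

\begin{proof}
The $z$-line is a dihedral cover of the $t$-line. The direct image of the constant sheaf
from the $s$-line is thus $1\oplus\tau_1\oplus\dots\oplus\tau_{(n-1)/2}$, with $\tau_j$
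of rank two. Let $\xi$ be a primitive $n$th root of unity. The pairs $(s(z),s(\xi z))$
form the symmetric correspondence
$$s^2+s'^2-(\xi+\xi^{-1})ss'+5(\xi-\xi^{-1})^2=0,$$
which acts on $\tau_j$ by $\xi^j+\xi^{-j}$. These eigenvalues are distinct, so we obtain
self-adjoint idempotents. The group $G_\Q$ permutes them through its action on $\xi$, and
the stabilizer of the $j$th is $G_{K_e}$ with $e=n/\gcd(n,j)$.

Let $\mathcal F$ be the local system given by the $H^1$ of \eqref{family}. Its parabolic
cohomology vanishes. The local invariants of $\mathcal F\otimes\tau_j$ have codimension
$4$ at $\infty$, codimension $2$ at $0$, and codimension $3$ at each of the other two
cusps. So its parabolic cohomology has dimension $4+2+3+3-8=4$.
\end{proof}

\section{$\ell$-adic representations}

\subsection{Orthogonal systems}\label{systems}
Let $K$ be a totally real field and $C$ a number field. An \emph{orthogonal system} $M$
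over $K$ consists of a finite set $S$ of places, polynomials $H_v\in C[T]$ for $v\notin S$,
and, for each $\ell$, a continuous representation of $G_K$ on a free
$C\otimes\Q_\ell$-module of rank four. For an embedding $\lambda:C\to\Ql$, let
$\rho_\lambda$ be the resulting representation over $\Ql$, and put
$r_\lambda=\rho_\lambda\otimes\chi_\ell^m$. We require:
\begin{itemize}
\item[(M1)] $r_\lambda$ preserves a nondegenerate quadratic form, and every complex
conjugation has trace zero.
\item[(M2)] For $v\notin S$ prime to $\ell$, $\rho_\lambda$ is unramified at $v$ and
$\Frob_v$ has characteristic polynomial $\lambda(H_v)$. The roots of $H_v$ are algebraic
integers, all of whose conjugates have absolute value $Nv^m$.
\item[(M3)] For $v\notin S$ above $\ell$, $\rho_\lambda$ is crystalline at $v$ with
Hodge--Tate weights $0,0,2m,2m$ at each embedding, and its linearized crystalline
Frobenius has characteristic polynomial $\lambda(H_v)$.
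\end{itemize}
Given $C\subset\C$, let $L(M,s)$ be the Euler product over $v\notin S$ formed from the $H_v$.

Suppose that $\G$ is defined over $K$. Its Scholl representation is a summand of the
middle cohomology of a smooth projective variety of even dimension $2m$, and has Hodge
types $(2m,0)$ and $(0,2m)$ \cite{Sch85,Sch96}. Consider a piece of rank four cut out by a
self-adjoint idempotent correspondence over $K$ with totally real coefficients. When
$\dim S_k(\G)=2$ this may be the whole representation. The corresponding space of cusp
forms is what we call a \emph{two-dimensional space}.

Such a piece is an orthogonal system. The quadratic form is the cup product. The two Hodge
numbers are equal because the idempotent is real, and complex conjugation exchanges the two
Hodge pieces. The remaining assertions follow from the theorems of Deligne, Katz--Messing
and Faltings. For the same reasons, the transcendental part of $H^2$ of a smooth projective
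surface with $p_g=2$ and geometric Picard number $h^{1,1}$ is an orthogonal system with $m=1$.

\subsection{Determinants}
The character $\varepsilon=\det r_\lambda$ has order at most two, and by (M2) it does not
depend on $\lambda$. Let $E/K$ be the extension which it defines. An involution of trace
zero in dimension four has determinant $1$, so $E$ is totally real.

\begin{prop}\label{disc}
For a surface over $\Q$ with $p_g=2$ and maximal Picard number,
$E=\Q(\sqrt{|{\rm disc}\,NS|})$, where $NS$ is the geometric N\'eron--Severi lattice. In
particular, let $\G$ be defined over $\Q$ and torsion-free, with regular cusps of widths
$n_i$ and $\dim S_3(\G)=2$. Then $E=\Q(\sqrt{\prod n_i})$.
\end{prop}

\begin{proof}
Identify quadratic characters with square classes. By Saito \cite{Sa}, the determinant of
$H^2(1)$ is, up to sign, the discriminant of the cup product on $H^2_{dR}$. Let $\delta$ be
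the determinant of the Galois action on $NS\otimes\Q$. The algebraic part of $H^2_{dR}$ is
$(NS\otimes\overline\Q)^{G_\Q}$, of discriminant $\delta\cdot{\rm disc}\,NS$. The
transcendental part is a split quadratic space, since the holomorphic two-forms span a
rational isotropic plane. Hence $\delta\varepsilon=\pm\delta\cdot{\rm disc}\,NS$, and the
sign is fixed by the fact that $E$ is real.

The elliptic modular surface of $\G$ has maximal Picard number, finite Mordell--Weil group
and fibres of types $I_{n_i}$ \cite{Sh}. So $|{\rm disc}\,NS|$ is $\prod n_i$ times a square.
\end{proof}

\subsection{Traces for $\Delta_3$}
For $S_3(\Delta_3)$ the proposition gives $E=\Q(\sqrt3)$, in which $7$ and $17$ are inert.
The trace $a_t$ of Frobenius on \eqref{family} over $\F_p$ is $1$ at $t=0,\infty$. Its other
values are:
\begin{center}\small\setlength{\tabcolsep}{3.5pt}
\begin{tabular}{c|cccccccccccccccc}
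$t$&1&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16\\ \hline
$p=7$&$-2$&3&3&$-2$&$-2$&$-2$\\
$p=17$&$-2$&3&$-2$&8&$-7$&3&$-2$&3&3&$-7$&$-2$&$-2$&$-2$&3&3&$-2$
\end{tabular}
\end{center}
On $\mathbb P^1(\F_7)$, the map \eqref{cubic} takes the value $2$ three times and each of
$0,1,3,4,\infty$ once. On $\mathbb P^1(\F_{17})$, it takes each of $1,10,14$ three times and
each of $0,2,3,8,9,11,13,15,\infty$ once. By the Lefschetz formula the trace of $\Frob_p$ is
$-\sum_sa_{t(s)}$, which equals $-10$ and $10$ respectively. An element of $O_4$ of
determinant $-1$ has eigenvalues $1,-1,u,u^{-1}$. Therefore
\begin{equation}\label{H7}
H_7=(T^2-7^2)(T^2+10T+7^2),\qquad H_{17}=(T^2-17^2)(T^2-10T+17^2).
\end{equation}

\section{Decomposition of the representations}

Over an algebraically closed field, a four-dimensional quadratic space is $U\otimes U$, where
$U$ is a plane with an alternating form. The group $SO_4$ is the image of $SL_2\times SL_2$,
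and the exchange of the factors has determinant $-1$. The isotropic planes are $L\otimes U$
and $U\otimes L$, with $L$ a line. We write $\As$ for tensor induction from a subgroup of
index two, and $\Ad$ for the three-dimensional adjoint representation.

In this section $\ell$ splits completely in $E$ and lies below no place of $S$. We write $r$
for the semisimplification of $r_\lambda$. It is again orthogonal, being the projection of
$r_\lambda$ to a Levi subgroup.

\begin{prop}\label{tensor}
There are semisimple representations $\sigma_1,\sigma_2:G_E\to GL_2(\Ql)$, unramified almost
everywhere, totally odd and with determinants of finite order, such that:
\begin{enumerate}
\item If $E=K$, then $r=\sigma_1\otimes\sigma_2$ and $\det\sigma_1\det\sigma_2=1$.
\item If $E\ne K$, then $\sigma_2$ is the conjugate of $\sigma_1$ over $K$, and
$r\cong\As(\sigma_1)\otimes\chi$ with $\chi$ of finite order.
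\item At each place of $E$ above $\ell$, one $\sigma_i$ is crystalline with weights $\pm m$
and the other is unramified.
\end{enumerate}
\end{prop}

\begin{proof}
Restricting $r$ to $G_E$ gives two homomorphisms to $PGL_2(\Ql)$. Since $H^2(G_E,\Q/\Z)=0$ by
Tate's theorem, they have lifts $\sigma_i$ with determinants of finite order. These are
semisimple and unramified almost everywhere.

Suppose $E\neq K$, and take $g\in G_K\setminus G_E$. After a change of basis in the second
factor, $r(g)$ is proportional to $x\otimes y\mapsto\sigma_1(g^2)y\otimes x$. We may then take
$\sigma_2$ to be the conjugate of $\sigma_1$, and $r$ agrees projectively with $\As(\sigma_1)$.
In both cases $r$ differs from the stated representation by a character, which has finite
order as one sees from determinants. In case (1) we absorb it into $\sigma_2$.

Let $c$ be a complex conjugation. Each $\sigma_i(c)$ is scalar or has determinant $-1$, and
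$r(c)=\pm\sigma_1(c)\otimes\sigma_2(c)$. Since $r(c)$ preserves the quadratic form, the two
determinants agree. Since it has trace zero, both are $-1$.

Let $v\mid\ell$. If a tensor product of local representations is crystalline, the factors
become crystalline after twisting by mutually inverse characters \cite{DM}. The weights of $r$
are $-m,-m,m,m$, so the weights of one factor differ by $2m$ and those of the other are equal.
Twisting further by powers of $\chi_\ell$, we find characters $\eta_{i,v}$ such that the
$\sigma_i\otimes\eta_{i,v}$ are crystalline with weights $\pm m$ and $0,0$. Their determinants
are unramified, so $\eta_{i,v}$ has finite order on inertia. Now twist $\sigma_1$ by a global
character of finite order which agrees with $\eta_{1,v}$ on inertia for every $v\mid\ell$, and
adjust $\sigma_2$ and $\chi$ accordingly. A crystalline representation with weights $0,0$ is
unramified, and (3) follows.
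\end{proof}

\begin{lemma}\label{types}
Each $\sigma=\sigma_i$ is of one of the following types.
\begin{itemize}
\item[(a)] Its image is finite.
\item[(b)] Its projective image is infinite, and it is induced from an algebraic Hecke
character of a quadratic extension of $E$.
\item[(c)] Its projective image is Zariski dense in $PGL_2$.
\end{itemize}
In types (a) and (b), $\sigma|_{G_F}$ is automorphic for every totally real $F\supset E$. In
type (b), $\sigma$ is ramified at some place above $\ell$.
\end{lemma}

\begin{proof}
The closure of the projective image is reductive. If it is neither finite nor $PGL_2$, then
$\sigma$ is a sum of two de Rham characters or is induced from one. A de Rham character of a
totally real field is a power of $\chi_\ell$ times a character of finite order. By (M2), a sum
of two such characters would have finite projective image. So $\sigma$ is of type (b).

A de Rham character with all weights zero has finite order, which gives the last assertion.
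Automorphy follows from automorphic induction in type (b). In type (a) it follows from class
field theory if the restriction is reducible, and otherwise from the totally odd Artin
conjecture, proved in \cite{PS}.
\end{proof}

\begin{lemma}\label{big}
For $\ell$ outside a set of density zero, the reduction of each $\sigma_i$ of type (c) has
image containing a conjugate of $SL_2(\F_\ell)$.
\end{lemma}

\begin{proof}
Regard $M$ as a compatible system over $\Q$, and let $G_\ell$ be the identity component of the
monodromy group of its semisimplification. By Larsen \cite[Theorem 3.17]{La}, for a set of
$\ell$ of density one, the Galois image in the adjoint group of $G_\ell$ contains the image of
a hyperspecial subgroup of the simply connected cover. In type (c), $\sigma_i$ defines a
projection of $G_\ell\otimes\Ql$ onto a simple factor $PGL_2$. So its projective image contains
a conjugate of the image of $SL_2(\Z_\ell)$. This group is perfect for $\ell\ge5$, and we
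conclude by taking commutators.
\end{proof}

Let $v\notin S$ be a place with $\varepsilon(v)=1$. The eigenvalues of Frobenius on
$\wedge^2r=\Ad\,\sigma_1\oplus\Ad\,\sigma_2$ are $1,1,x^{\pm1},y^{\pm1}$, where $x$ and $y$ are
the ratios of its eigenvalues on $\sigma_1$ and $\sigma_2$. Call $v$ \emph{degenerate} if $x=1$
or $y=1$. This depends only on $H_v$. By (M3), when $v\mid\ell$ it can be tested on the
crystalline Frobenius.

\begin{lemma}\label{degenerate}
If for some $\lambda$ neither $\sigma_i$ is of type (a), then the degenerate places have density
zero. This holds whenever $E\ne K$.
\end{lemma}

\begin{proof}
In $PGL_2$, and in the normalizer of a maximal torus, the elements with equal eigenvalues form a
nowhere dense closed subset. Apply Chebotarev's theorem. If $E\ne K$, the $\sigma_i$ are conjugate
and one of them has distinct Hodge--Tate weights at some place.
\end{proof}

\begin{prop}\label{O4}
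For $S_3(\Delta_3)$, the image of $r_\lambda$ is Zariski dense in $O_4$. In particular $\Delta_3$
is a noncongruence subgroup.
\end{prop}

\begin{proof}
Suppose that $\sigma_1$ is induced from a character $\theta$ of a quadratic extension $L$ of
$E=\Q(\sqrt3)$. Let $p$ be $7$ or $17$, and let $pu_p$ be a root of the second factor of $H_p$ in
\eqref{H7}. It is not $p$ times a root of unity, since $p\nmid10$. The eigenvalues of $r(\Frob_p^2)$
are $1,1,u_p^{\pm2}$, so those of $\sigma_1(\Frob_p^2)$ have ratio $u_p^{\pm2}$. Hence $p\OO_E$ splits
in $L$, and $u_p^2=(\theta/\theta')(\mathfrak P)$ for a prime $\mathfrak P\mid p$, where the dash denotes
conjugation over $E$.

By Proposition \ref{tensor}(3), the infinity type of $\theta/\theta'$ is $a\mapsto\tau(a/a')^2$ for a
single embedding $\tau$ of $L$. So a power of $u_p$ lies in $\tau(L)$. That power is irrational, and
therefore $\Q(u_p)\subset\tau(L)$. But $\Q(u_7)=\Q(\sqrt{-6})$ and $\Q(u_{17})=\Q(\sqrt{-66})$, and a
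quartic field cannot contain $\sqrt3$, $\sqrt{-6}$ and $\sqrt{-66}$.

Thus both $\sigma_i$ are of type (c). Their adjoints have different Hodge--Tate weights at each place
above $\ell$, so they are not isomorphic on any open subgroup. By Goursat's lemma the closure of the
image contains $SO_4$, and it is $O_4$ because $\varepsilon\ne1$. For a congruence subgroup the
representation would become reducible over a number field.
\end{proof}

\section{The case $E=\Q$}

In this section and the next we take $K=C=\Q$.

\begin{theorem}\label{fxh}
If $E=\Q$, there are a newform $f$ of weight $k$ and an eigenform $h$ of weight one, with mutually
inverse characters, such that $\rho_\ell^{ss}\cong\rho_f\otimes\rho_h$ for every $\ell$. Up to finitely
many factors, $L(M,s)=L(f\times h,s)$ is an automorphic $L$-function of $GL_4$ over $\Q$.
\end{theorem}

\begin{proof}
Choose $\ell>\max(5,k)$ as in Lemma \ref{big}, and let $\sigma_2$ be the factor unramified at $\ell$.
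A factor of type (c) has modular reduction by \cite{KW}. So $\sigma_1\otimes\chi_\ell^{-m}$ comes from
a newform $f$ of weight $k$, by Lemma \ref{types} or by the lifting theorem recalled as Theorem
\ref{regular}(1) below.

The factor $\sigma_2$ is not of type (b). An odd representation which is unramified at $\ell\geq7$ and
almost everywhere else, and whose reduction is modular with image containing $SL_2(\F_\ell)$, comes from
a form of weight one \cite{PS}. It then has finite image, so type (c) is impossible too. Hence $\sigma_2$
is of type (a), and it comes from a cusp form or Eisenstein series $h$ of weight one. The isomorphism
for one $\ell$ implies it for all, and $f\times h$ is automorphic by \cite{Ra1}.
\end{proof}

\section{ASD congruences}

Let $\mathcal S\subset S_k(\G)$ be a two-dimensional space over $\Q$ with rational coefficients. Following
\cite[\S7]{ALL}, we say that a $p$-adically integral form satisfies the \emph{ASD congruence given by}
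$T^2-AT+B$ if \eqref{asd} holds. We require the roots of this polynomial to be algebraic integers all of
whose conjugates have absolute value $p^m$. If the rational parameter at $\infty$ is an irrational multiple
of $q^{1/\mu}$, the congruence is read with Scholl's convention, explained in \cite[\S2]{KS}. An \emph{ASD
basis at $p$} is a basis of $\mathcal S\otimes\overline\Q_p$ consisting of such forms.

\begin{theorem}\label{ASD}
The following hold apart from finitely many primes $p$.
\begin{enumerate}
\item If $E=\Q$, there is an ASD basis at every $p$. Its polynomials have the form
$T^2-\zeta a_p(f)T+\zeta^2\chi_f(p)p^{k-1}$, where $f$ is as in Theorem \ref{fxh}, $\chi_f$ is its
character, and $\zeta$ is a root of unity.
\item If $E\ne\Q$, there is an ASD basis at every nondegenerate $p$ split in $E$. These primes have
density $1/2$.
\item If $p$ is inert in $E$ and does not divide $\Tr\,\rho_\ell(\Frob_p)$, there is an ASD basis at $p$.
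\item If $k=3$ and the monodromy group of $r_\ell$ is $O_4$, there is an ASD basis at a set of primes of
density one. This applies to $S_3(\Delta_3)$.
\end{enumerate}
\end{theorem}

Let $p$ be large, and let $V$ be the crystalline module of $\rho_p$ over $\overline\Q_p$, with Frobenius
$\phi$. It is a quadratic space, and $p^{-m}\phi$ is an isometry of determinant $\varepsilon(p)$. The Hodge
filtration is given by the isotropic plane $\Fil=\mathcal S\otimes\overline\Q_p$.

\begin{lemma}\label{scholl}
Let $g\in\Fil$ be integral, and let $\mu_1,\mu_2$ be roots of $H_p$ with $\ord_p(\mu_1\mu_2)=2m+e$,
$e\ge0$. Suppose that $(\phi-\mu_1)(\phi-\mu_2)g$ is zero or is an eigenvector of $\phi$ with unit
eigenvalue. Then $p^eg$ satisfies the ASD congruence given by $(T-p^{2m}/\mu_1)(T-p^{2m}/\mu_2)$.
\end{lemma}

\begin{proof}
By \cite{Sch85}, in the form stated in \cite[\S2]{KS}, expansion at $\infty$ extends to a $\phi$-stable
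lattice containing the integral cusp forms. On this lattice the $n$th coefficient is defined modulo
$(pn)^{2m}$, and $\phi$ replaces $a(n)$ by $p^{2m}a(n/p)$. Iterating $\phi$ shows that all these
coefficients vanish for an eigenvector with unit eigenvalue. So in either case
$$\mu_1\mu_2\,a(n)-(\mu_1+\mu_2)p^{2m}a(n/p)+p^{4m}a(n/p^2)\equiv0\pmod{(pn)^{2m}}.$$
Divide by $\mu_1\mu_2$ and replace $n$ by $np$.
\end{proof}

\subsection{Proof of Theorem \ref{ASD}}

\subsubsection{Case I. $\varepsilon(p)=1$}
Write $V=U_1\otimes U_2$, numbering the factors so that $\Fil=u\otimes U_2$ for some $u\in U_1$. Then
$\phi=p^m\phi_1\otimes\phi_2$ with $\phi_i\in SL(U_i)$. The decomposition
$\mathfrak{so}(V)=\mathfrak{sl}(U_1)\oplus\mathfrak{sl}(U_2)$ corresponds to the decomposition
$\wedge^2r_p=A_1\oplus A_2$ of the local Galois representation into simple ideals. The filtration on
$\mathfrak{sl}(U_2)$ is trivial. So $A_2$ is unramified at $p$, and the eigenvalues $\gamma^{\pm1}$ of
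$\phi_2$ are units.

Suppose that $\phi_2$ has a basis of eigenvectors $e_\pm$. The vectors $u\otimes e_\pm$ form a basis of
$\Fil$. They lie in the $\phi$-stable planes $U_1\otimes e_\pm$, on which $\phi$ has determinant
$p^{2m}\gamma^{\pm2}$. By Lemma \ref{scholl} with $e=0$, any integral normalization of them is an ASD
basis. If $p$ is nondegenerate, then $\gamma\ne\gamma^{-1}$. Together with Lemma \ref{degenerate}, this
proves (2).

Now let $E=\Q$, so that $A_1$ and $A_2$ are representations of $G_\Q$. Semisimple orthogonal representations
which are linearly isomorphic are conjugate in $O_4$. Theorem \ref{fxh} and a comparison of weights therefore
give $A_1^{ss}\cong\Ad\,\rho_f$ and $A_2^{ss}\cong\Ad\,\rho_h$. Over some number field $L$, the image of
$A_2$ is thus a unipotent subgroup of $PGL_2$. It defines a homomorphism $G_L\to\overline\Q_p$ unramified
above $p$, which is zero by class field theory.

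Hence $A_2$ has finite image, and $\phi_2$ has finite order and is diagonalizable. The roots of each resulting
ASD polynomial have the same ratio as the roots of the Hecke polynomial of $f$, and their product is $p^{2m}$
times a root of unity. This proves (1).

\subsubsection{Case II. $\varepsilon(p)=-1$}
Here $H_p=(T^2-p^{2m})(T^2-aT+p^{2m})$, where $a$ is the trace. If $p\nmid a$, the second factor has a unit
root $\alpha$ and a root $\beta$ of valuation $2m$. Let $e_\alpha,e_\beta,e_+,e_-$ be eigenvectors of $\phi$
for $\alpha,\beta,p^m,-p^m$.

Weak admissibility gives $e_\alpha\notin\Fil=\Fil^\perp$. So $\Fil$ meets
$e_\alpha^\perp=\langle e_\alpha,e_+,e_-\rangle$ in a line, spanned by $g_1$, say. The projection of $g_1$ to
$\langle e_+,e_-\rangle$ is nonzero and isotropic, so both of its coordinates are nonzero. We can therefore
complete $g_1$ to a basis of $\Fil$ by a vector $g_2$ with no $e_-$-component. Then
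$$(\phi^2-p^{2m})g_1\in\langle e_\alpha\rangle,\qquad(\phi-\beta)(\phi-p^m)g_2\in\langle e_\alpha\rangle.$$
Scale $g_1,g_2$ to be integral. By Lemma \ref{scholl}, $g_1$ and $p^mg_2$ form an ASD basis, with polynomials
$T^2-p^{2m}$ and $(T-\alpha)(T-p^m)$. This proves (3).

Finally, if $k=3$ and $p\mid a$, then $\Tr\,r_\ell(\Frob_p)=a/p$ is one of $0,\pm1,\pm2$. The trace is
nonconstant on $O_4\setminus SO_4$, so under the hypothesis of (4) such primes have density zero. Thus (4)
follows from (2) and (3). \qed

\medskip
In (1) the number $B/p^{k-1}$ is a root of unity, as originally conjectured. In (2) and (3) it need not be.
The counterexample of \cite{KS} to the original conjecture has $k=3$ and $d=2$, and its exceptional primes are
those inert in $\Q(\sqrt5)$.

\section{Hilbert modular forms of partial weight one}

\subsection{Statement}
Let $F$ be a totally real field in which $\ell\ge7$ splits completely. Fix an isomorphism $\Ql\cong\C$, and use
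it to identify the places $v\mid\ell$ with the real places. Let $\OO$ be the ring of integers of a sufficiently
large finite extension of $\Q_\ell$, with uniformizer $\varpi$.

Let $\sigma:G_F\to GL_2(\OO)$ be unramified almost everywhere, with totally odd determinant $\psi$ of finite
order. We call $\sigma$ \emph{modular of weight} $(k_v)$ if its Frobenius eigenvalues are almost everywhere the
Satake parameters of the unitary automorphic representation generated by a Hilbert cusp form of that weight.
Throughout this section we assume that
\begin{equation}\label{resid}
\bar\sigma\text{ is modular and its image contains }SL_2(\F_\ell).
\end{equation}
Fix a finite set $\Sigma$ containing the places above $\ell\infty$ and those where $\sigma$ ramifies. We use the
following known result in regular weight.

\begin{theorem}\label{regular}
Choose integers $n_v\ge1$ for $v\mid\ell$. Consider the lifts of $\bar\sigma$ with determinant $\psi$ which are
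unramified outside $\Sigma$, crystalline with weights $\pm n_v$ at each $v\mid\ell$, and ordinary at $v$ whenever
$2n_v>\ell-2$.
\begin{enumerate}
\item Each of them is modular of weight $(2n_v+1)$ and level prime to $\ell$. Its Satake parameters at $v\mid\ell$
are the eigenvalues of the crystalline Frobenius.
\item The deformation ring defined by these conditions is finite over $\OO$.
\end{enumerate}
\end{theorem}

The local conditions are potentially diagonalizable. So (1) follows from \cite[Theorem 4.2.1]{BLGGT},
\cite{BLGG} and the local-global compatibility of \cite{Sk}. Part (2) follows from \cite[Theorem 4.4.1]{BLGGT}
and \cite[Theorem 10.1]{Th}; see \cite{Al} for the passage to $GL_2$ over $F$. Our aim is the following
extension of (1).

\begin{theorem}\label{lifting}
Assume \eqref{resid}, and let $2m\le\ell-2$. Suppose that the places above $\ell$ are divided into nonempty sets
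$I$ and $J$ such that
\begin{itemize}
\item for $v\in J$, $\sigma$ is crystalline at $v$ with weights $\pm m$;
\item for $v\in I$, $\sigma$ is unramified at $v$, with distinct Frobenius eigenvalues $\alpha_v,\beta_v$.
\end{itemize}
Then $\sigma$ is modular, of weight $k$ at $J$ and weight $1$ at $I$.
\end{theorem}

\subsection{Approximation in regular weight}
The next proof compares a lower bound for a deformation ring with a finiteness theorem, as in \cite{KW}. Put
$n_j=(\ell-1)\ell^j$.

\begin{lemma}\label{approx}
Choose $\gamma_v\in\{\alpha_v,\beta_v\}$ for each $v\in I$. After enlarging $\OO$, there are, for infinitely many
$j$, lifts $\sigma^{(j)}$ over $\OO$ as in Theorem \ref{regular}, with $n_v=m$ on $J$ and $n_v=n_j$ on $I$, which
converge uniformly to $\sigma$. At $v\in I$, $\sigma^{(j)}$ has a subcharacter $\chi_\ell^{n_j}\mu_{j,v}$ with
$\mu_{j,v}$ unramified, and $\mu_{j,v}(\Frob_v)\to\gamma_v$.
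\end{lemma}

\begin{proof}
\emph{Local rings.} Let $R_v^\square$ be the framed deformation ring at $v$ with determinant $\psi$. For $v\in I$,
let $\theta_v$ be the universal deformation of the unramified character sending $\Frob_v$ to $\bar\gamma_v$. It is
defined over $\Lambda_v[[y_v]]$, where $\Lambda_v=\OO[[1+\ell\Z_\ell]]$ records its restriction to inertia. Over
$R_v^\square\hat\otimes\Lambda_v[[y_v]]$, let $\mathcal G_v\subset\mathbb P^1$ be the scheme of lines on which
$G_{F_v}$ acts by $\theta_v$.

The character $\bar\theta_v^2\bar\psi^{-1}$ is unramified and $F_v=\Q_\ell$, so its $H^2$ vanishes. Hence the
cocycles with values in $\theta_v^2\psi^{-1}$ form a free module of rank two, compatibly with base change. A point
of $\mathcal G_v$ is given by a line and such a cocycle. So at each closed point $\mathcal G_v$ is formally smooth
of relative dimension three over $\Lambda_v[[y_v]]$. Its closed fibre is connected, being supported on the projective
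space of an eigenspace. Thus $\mathcal G_v$ is integral of dimension six.

Let ${\rm Spec}\,R_v$ be the image of $\mathcal G_v$. Since $\alpha_v\ne\beta_v$, the fibre over the point
$(\sigma,\gamma_v)$ is a single point. So $R_v$ has relative dimension $5$ over $\OO$.

For $v\in J$ let $R_v$ be the crystalline quotient of $R_v^\square$ with weights $\pm m$. For the other $v\in\Sigma$
let it be the reduced $\ell$-torsion-free quotient. These rings are equidimensional, of relative dimension $4$ for
$v\in J$, $3$ for finite $v\nmid\ell$, and $2$ for real $v$. The completed tensor product $R^{loc}$ of all the $R_v$
is therefore equidimensional of dimension $1+3|\Sigma|+|I|$.

\emph{The global ring.} Let $R$ classify the deformations of $\bar\sigma$ unramified outside $\Sigma$ with determinant
$\psi$, together with characters $\theta_v$, subject to these local conditions. By \cite[\S4.1]{Kis} and \eqref{resid},
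a power series ring over $R$ in $4|\Sigma|-1$ variables has the form
$$R^{loc}[[X_1,\dots,X_{a+|\Sigma|-1}]]/(f_1,\dots,f_a).$$
So every component of $R$ has dimension at least $1+|I|$. This is the dimension of
$\Lambda=\hat\otimes_{v\in I}\Lambda_v$.

Let $\kappa_j:\Lambda\to\OO$ be the point at which each $\theta_v$ equals $\chi_\ell^{n_j}$ on inertia. The fibre of
$\mathcal G_v$ at $\kappa_j$ is flat over $\OO$, so its points of characteristic zero are dense. They are ordinary of
weights $\pm n_j$, and they are crystalline because $2n_j\ge2$. Moreover each $y_v$ is integral over $R_v^\square$ on
this fibre, since the values of $\theta_v$ are eigenvalues. By Theorem \ref{regular}(2), the reduced fibre of $R$ at
$\kappa_0$ is finite over $\OO$. Hence $R$ is finite over $\Lambda$. Let ${\rm Spec}\,R'$ be a reduced irreducible
component through the point $x$ given by $(\sigma,\gamma)$. The dimension bound shows that $\Lambda$ injects into $R'$.

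\emph{Passage to the limit.} Let $d$ be the degree of $R'$ over $\Lambda$. Since $\Lambda$ is normal, each $b\in R'$ has
a characteristic polynomial $P_b\in\Lambda[T]$. Extend $\kappa_j$ to the integral closure of $\Lambda$ in a normal closure
of ${\rm Frac}\,R'$. Composing with the $d$ embeddings of $R'$ gives points $x_{j,1},\dots,x_{j,d}$ above $\kappa_j$ with
$\kappa_j(P_b)=\prod_i(T-x_{j,i}(b))$.

These points have degree at most $d$, so after enlarging $\OO$ they all take values in $\OO$. By compactness, along a
subsequence each $x_{j,i}$ converges uniformly to a point $x_i$. Since $\kappa_j\to x|_\Lambda$, the value $x(b)$ is one of
the $x_i(b)$ for every $b$. It follows that $x=x_i$ for some $i$. The points $x_{j,i}$ give the required lifts.
\end{proof}

\subsection{Forms and operators}
We use the notation of \cite[\S1]{Kat}; see also \cite{AG}. Fix $N\ge4$ prime to $\ell$. For a fractional ideal $\fc$, let
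$X_\fc$ be the moduli scheme over $\Z_\ell$ of $\fc$-polarized Hilbert--Blumenthal abelian varieties with $\mu_N$-structure.
It is smooth with geometrically irreducible fibres, and up to isomorphism depends only on the narrow class of $\fc$. Its Hodge
bundle is a sum of line bundles $\omega_v$, $v\mid\ell$.

A \emph{form} of weight $\mathbf k=(k_v)$ is a family $g=(g_\fc)$ of sections of
$\omega^{\mathbf k}=\otimes\,\omega_v^{k_v}$. Evaluation at the Tate object with character group $\OO_F$ and period lattice
$\fc^{-1}$ gives an expansion $\sum_{\nu\in\fc^{-1}}a_\fc(\nu)q^\nu$. Modulo $\varpi^t$, this expansion determines a section
over the ordinary locus.

The partial Hasse invariant $h_v$ is a section of $\omega_v^{\ell-1}$ modulo $\ell$ with expansion $1$. The divisors
$D_v=\{h_v=0\}$ are smooth and meet transversally. The power $h_v^{\ell^j}$ has a canonical lift modulo $\ell^{j+1}$, obtained
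by raising local lifts of $h_v$ to that power.

For $v\mid\ell$, let $\ell_v\in\OO_F\otimes\Z_\ell$ have component $\ell$ at $v$ and $1$ elsewhere. The central operator is
$$(S_vg)_\fc(A,\omega)=g_{\fc v^2}(A/A[v],\omega'),$$
where $\omega'$ pulls back to $\ell_v\omega$. It is induced by isomorphisms of the moduli schemes and their bundles. Like the
central operators $S_w$ for $w\nmid N\ell$, it commutes with multiplication by the lifts of the $h_v^{\ell^j}$.

Let $\pi$ be a cuspidal representation of weight $(2m_v+1)$, unramified above $\ell$, with central character $\psi$ and unitary
Hecke eigenvalues $b(\mathfrak n)$. Redefine $b(\mathfrak n)$ to be $0$ when $\mathfrak n$ is divisible by a place of $\Sigma$
prime to $\ell$. For $N$ sufficiently divisible in terms of $\Sigma$ and the conductor, $\pi$ contains a form with
\begin{equation}\label{expansion}
a_\fc(\nu)=b(\nu\fc)\prod_{v\mid\ell}\bigl(\ell^{\ord_v\fc}\nu_v\bigr)^{m_v}\qquad(\nu\gg0).
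\end{equation}
Here $\nu_v$ is the image of $\nu$ in $F_v$. This form is integral, and $S_w$ acts on it by $\psi(w)$ for all $w\nmid N$.

Now fix $v\mid\ell$ and a weight with $k_v=1$. Away from $D_v$, the group $A[v]$ has a canonical multiplicative subgroup $C_0$.
Put $\Phi(A)=(A/C_0)\otimes v$. This defines a map from $X_\fc$ to $X_{\fc/v}$ over that locus, together with an \'etale isogeny
$\Phi(A)\to A$. Define $Vg$ by evaluating $g$ on $\Phi(A)$, with the differential and level structure pulled back from $A$. On
expansions, $V$ replaces $a_\fc(\nu)$ by $a_{\fc/v}(\nu)$.

Modulo $\ell$, the map $\Phi$ is the partial Frobenius. It extends to the whole special fibre as a finite, purely inseparable map
of degree $\ell$, with $\Phi^*D_v=\ell D_v$. The isogeny acts as $h_v$ on $\omega_v$ and invertibly on the other factors.
Consequently, modulo $\varpi$,
\begin{equation}\label{Vpole}
V\text{ turns a pole of order }n\text{ along }D_v\text{ into one of order }\ell n+1.
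\end{equation}

Let $Y_\fc$ classify pairs $(A,C)$ with $C\subset A[v]$ of order $\ell$. The maps $p_1(A,C)=A\in X_\fc$ and
$p_2(A,C)=A/C\in X_{\fc v}$ are finite and flat. Indeed $A[v^\infty]$ has dimension one and height two, so Serre--Tate theory
reduces this to the case of the modular curve. Pullback by the isogeny, followed by the trace, gives a map of vector bundles
$p_{1*}p_2^*\omega^{\mathbf k}\to\omega^{\mathbf k}$.

\begin{lemma}\label{hecke}
This map is $\ell T_v$ for a map $T_v$ defined over all of $X_\fc$. Away from $D_v$ we have $T_v=U+VS_v$, where $U$ replaces
$a_\fc(\nu)$ by $a_{\fc v}(\nu)$ and satisfies $U(\Phi^*a\cdot g)=a\,Ug$ for functions $a$.
\end{lemma}

\begin{proof}
Over the formal complement of $D_v$, the scheme $Y_\fc$ is the disjoint union of the loci where $C=C_0$ and where $C$ is \'etale.
On the first, $p_1$ is an isomorphism, and the contribution is $\ell^{k_v}VS_v=\ell VS_v$. On the second, $p_2$ is an isomorphism
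and $p_1=\Phi p_2$. The trace along $\Phi$ vanishes modulo $\ell$, so this contribution is $\ell U$, with $U$ linear as stated.
Its effect on expansions is read off from the Tate object. The whole map thus vanishes on a dense open subset of the reduced special
fibre, and so is divisible by $\ell$.
\end{proof}

\begin{lemma}\label{poles}
Let $g$ be a form modulo $\varpi^t$ with $k_v=1$, defined on the ordinary locus. Suppose that $g_\fc$ depends only on the narrow class
of $\fc$, up to units of $\OO$. If $T_vg=bg$ with $b\in\OO$, then $g$ is regular at the generic points of $D_v$.
\end{lemma}

\begin{proof}
Let $Q_t$ be the product over $\fc$ of the modules of polar parts, modulo $\varpi^t$, at the generic points of $D_v$. The
correspondence $Y_\fc$ preserves the set of these points, so $T_v$ acts on $Q_t$. By flatness there are equivariant exact sequences
$0\to Q_1\to Q_{i+1}\to Q_i\to0$. If $g$ has a pole, consider the least power of $\varpi$ modulo which it has one. We obtain a family
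$u$ of rational sections modulo $\varpi$ whose largest pole order along $D_v$ is some $n\ge1$, and for which $T_vu-bu$ is regular there.

By \eqref{Vpole}, the largest pole order of $VS_vu$ is $\ell n+1$. To bound $Uu$, note that $U=T_v-VS_v$ sends regular sections to
sections with at most simple poles. Choose a function $a$ of order exactly $n$ along each component of $D_v$. Then $\Phi^*a\cdot u$ is
regular, so $a\,Uu$ has at most simple poles. Hence $Uu$ has poles of order at most $n+1<\ell n+1$. It follows that $T_vu-bu$ has a pole
of order $\ell n+1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{lifting}}
Let $\mathbf k$ be $k$ on $J$ and $1$ on $I$. Let $X_\fc^\circ$ be the complement of the $D_v$ with $v\in I$. Fix $\gamma=(\gamma_v)$.
By Theorem \ref{regular}(1), the lifts of Lemma \ref{approx} come from forms $f_j$, which we normalize by \eqref{expansion}. Their Swan
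conductors away from $\ell$ are those of $\bar\sigma$, so one $N$ serves for all $j$ and $\gamma$.

We claim that the expansions of the $f_j$ converge, uniformly in $\fc$ and $\nu$. Away from $\ell$ the Hecke eigenvalues $b_j$ converge to
those determined by $\sigma$. At $v\in J$, Fontaine--Laffaille theory shows that $\ell^mb_j(v)$ converges to $\ell^m$ times the trace of the
crystalline Frobenius of $\sigma$. Neither limit depends on $\gamma$. At $v\in I$, put $e=\ord_v(\nu\fc)$ and write
$\ell^{\ord_v\fc}\nu_v=\ell^eu$ with $u$ a unit. The factor at $v$ in \eqref{expansion} is $b_j(v^e)\ell^{en_j}u^{n_j}$. The Satake parameters
are $\ell^{-n_j}\mu_{j,v}(\Frob_v)$ and $\ell^{n_j}$ times a unit, so this factor tends to $\gamma_v^e$ uniformly. This proves the claim.

For $j$ large in terms of $t$, the quotient $f_j/\prod_{v\in I}h_v^{2\ell^j}$ is a form of weight $\mathbf k$ on $X^\circ_\fc$ modulo
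$\varpi^t$, with the same expansion as $f_j$. By the claim it is independent of $j$. We obtain a compatible sequence $g^\gamma$ of forms modulo
$\varpi^t$, with $S_wg^\gamma=\psi(w)g^\gamma$ for $w\nmid N$. Put
$$g=\sum_\gamma\Bigl(\prod_{v\in I}\pm\gamma_v\Bigr)g^\gamma,$$
where the sign is $+$ for $\alpha_v$ and $-$ for $\beta_v$.

In the coefficients of $g$, the factor at $v\in I$ is $\alpha_v^{e+1}-\beta_v^{e+1}$. So $g\ne0$, and the expansions show that $g_\fc$ depends,
up to units, only on the narrow class of $\fc$. Since $\psi(v)=\alpha_v\beta_v$, Lemma \ref{hecke} gives
$$T_vg=(\alpha_v+\beta_v)g\qquad(v\in I).$$
By Lemma \ref{poles}, $g$ modulo $\varpi^t$ is regular outside a subset of codimension two. The scheme $X_\fc\otimes\OO/\varpi^t$ is
Cohen--Macaulay, so $g$ extends over it. As $F\ne\Q$, Koecher's principle extends it further to a toroidal compactification. By the theorem on
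formal functions, $g$ is then a form over $\OO$.

Over $\C$, the coefficients of $g_\fc$ have the shape \eqref{expansion}. So the $g_\fc$, suitably rescaled, are the components of an adelic
Hilbert modular form with central character $\psi$. It is cuspidal because its weight is not parallel. Its coefficients show that it has Hecke
eigenvalue $\Tr\,\sigma(\Frob_w)$ for almost all $w$. \qed

\section{Modularity}

We need Taylor's potential modularity theorem in a form which keeps $\ell$ split.

\begin{theorem}[Taylor, Snowden]\label{potential}
Let $E/K$ be a Galois extension of totally real fields, and let $\ell\ge7$ split completely in $E$. Consider finitely many totally odd
representations $G_E\to GL_2(\overline\F_\ell)$ whose images contain $SL_2(\F_\ell)$. There is a totally real Galois extension $F/K$ containing
$E$, in which $\ell$ splits completely, such that their restrictions to $G_F$ are modular and have the same images.
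\end{theorem}

For one representation and $E=K$ this is proved in \cite[\S8]{Sn}, following \cite{Tay}. The general case needs only the usual restriction of
scalars, as in \cite[\S3.1]{BLGGT}. Over a common solvable totally real extension $E'/E$, Taylor's twisted moduli varieties acquire the required
local points. Moret-Bailly's theorem, applied to the restriction of scalars of their product from $E'$ to $K$, gives a totally real Galois
extension $F_0/K$, split at $\ell$ and linearly disjoint from any given field, with modularity over $F_0E'$. The solvable descent of
\cite[\S8]{Sn} then gives modularity over $F=F_0E$.

\begin{theorem}\label{main}
Let $M$ be an orthogonal system over a totally real field $K$, and fix $C\subset\C$. There is a totally real Galois extension $F/K$ over which
$M$ has, at almost all places, the local factors of an automorphic representation of $GL_4$. The function $L(M,s)$ extends meromorphically to
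$\C$. After finitely many Euler factors are modified by rational functions of $Nv^{-s}$, the product
$\Lambda(s)=\bigl((2\pi)^{-s}\G(s)\bigr)^{2[K:\Q]}L(M,s)$ satisfies
$$\Lambda(s)=c\,Q^{-s}\,\overline{\Lambda(k-\bar s)}$$
for some constants $c\ne0$ and $Q>0$.
\end{theorem}

\begin{proof}
Choose $\ell>\max(5,k)$, completely split in $E$, prime to $S$, and as in Lemma \ref{big}. If the degenerate places have density zero, require
also that none of them lie above $\ell$. Choose $\lambda$ and $\Ql\cong\C$ compatibly with $C\subset\C$. Let $F$ be given by Theorem
\ref{potential} for the reductions of those $\sigma_i$ which are of type (c).

We claim that each $\sigma_i|_{G_F}$ is automorphic. By Lemma \ref{types} we may assume that $\sigma_i$ is of type (c). Let $I$ be the set of
places of $F$ above $\ell$ where it is unramified, and $J$ the complement. If $J$ were empty, $\sigma_i$ would have finite image by the weight one
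theorem of \cite{PS}. If $I$ is empty, Theorem \ref{regular}(1) applies. Otherwise both factors have distinct Hodge--Tate weights somewhere, so
neither is of type (a). By Lemma \ref{degenerate} and the choice of $\ell$, the Frobenius eigenvalues of $\sigma_i$ at each $v\in I$ are distinct.
Theorem \ref{lifting} now proves the claim.

The same holds over any $F'$ with $E\subset F'\subset F$ and $F/F'$ solvable. Again we may assume type (c), and by induction that $F/F'$ is cyclic
of prime degree. By strong multiplicity one and cyclic base change, the form over $F$ descends to a holomorphic form over $F'$. This form has a
Galois representation \cite{Ja}, which agrees with $\sigma_i$ on $G_F$. As $\sigma_i|_{G_F}$ is irreducible, the two differ by a character of
${\rm Gal}(F/F')$, and we twist the form by it.

By Brauer's theorem the trivial character of ${\rm Gal}(F/K)$ is $\sum_jc_j\Ind_{F_j}^K\eta_j$, with $c_j\in\Z$, $F/F_j$ solvable and $\eta_j$
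one-dimensional. Up to finitely many factors,
$$L(M,s+m)=\prod_jL(r|_{G_{F_j}}\otimes\eta_j,s)^{c_j}.$$
If $F_j\supset E$, then $r|_{G_{F_j}}$ is a twist of $\sigma_1\otimes\sigma_2$, which is automorphic on $GL_4$ by \cite{Ra1}. This applies in
particular to $F$. Otherwise it is a twist of $\As(\sigma_1|_{G_{EF_j}})$, which is automorphic by \cite{Ra2}. So each factor, once completed, is
meromorphic and has the standard functional equation.

Every real place of $F_j$ splits in $EF_j$. Its parameter is the product of those of weight $k$ and weight $1$, and contributes
$\bigl((2\pi)^{-s-m}\G(s+m)\bigr)^2$ up to a constant. Since $\sum_jc_j[F_j:K]=1$, the theorem follows.
\end{proof}

\begin{cor}
The following $L$-functions extend meromorphically to $\C$.
\begin{enumerate}
\item That of the Scholl representation of any two-dimensional space of cusp forms of odd weight $k\ge3$ over a totally real field.
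\item That of the Scholl representation of $S_3(\Delta_n)$, for every odd $n\geq3$.
\item That of $H^2$ of any smooth projective surface over a totally real field with $p_g=2$ and maximal Picard number.
\end{enumerate}
\end{cor}

\begin{proof}
Use Sec.~\ref{systems} and Proposition \ref{tower}. In (3) the algebraic classes contribute an Artin $L$-function.
\end{proof}

Hilbert forms of partial weight one without complex multiplication were first found by computation \cite{MS}, and no general construction of
motives for them is known. Proposition \ref{O4} and the proof of Theorem \ref{main} give such a form together with a geometric realization.

\begin{cor}
There is a Hilbert cusp form without complex multiplication, over a totally real field $F\supset\Q(\sqrt3)$, of weight $3$ at half of the real
places and weight $1$ at the others, with the following property. The tensor product of its Galois representation with a Galois conjugate is a
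twist of the Scholl representation of $S_3(\Delta_3)$, restricted to $G_F$.
\end{cor}

\end{document}
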